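\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\calD}{\mathcal D}
\newcommand{\calZ}{\mathcal Z}
\newcommand{\grB}{\mathfrak B}
\newcommand{\grL}{\mathfrak L}
\newcommand{\grM}{\mathfrak M}
\newcommand{\grN}{\mathfrak N}
\newcommand{\grP}{\mathfrak P}
\newcommand{\grS}{\mathfrak S}
\newcommand{\grJ}{\mathfrak J}
\DeclareMathOperator{\meas}{meas}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\title[Exceptional sets for sums of cubes]{Exceptional sets for sums of four and five cubes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11P05, 11P55, 11L15}
\keywords{Exceptional sets, Waring's problem, Hardy-Littlewood method}
\begin{abstract}
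We estimate the fourth moment of a cubic Weyl sum over the fibres of the maps $\alpha\mapsto p^3\alpha$, on average over the prime $p$. This gives an efficient means of adjoining two cubes to an additive form. We deduce that all but $O(N^{0.665})$ of the natural numbers up to $N$ are sums of five positive cubes. We show also that all but $O(N^{0.856})$ are sums of four.
\end{abstract}
\maketitle

\section{Introduction}
A familiar way of bounding the exceptional set in an additive problem is to begin with a subform whose values are fairly dense, and then to adjoin the remaining variables, each of which thins out the exceptions. In Waring's problem for cubes, Weyl's inequality saves a factor $N^{1/6}$ for each variable adjoined, where $N$ is the size of the integers considered. Kawada and Wooley \cite{KW2010} showed that more can be saved when the exceptional set is already smaller than $N^{5/6}$. This condition is not known for four cubes, and so their method brings no gain for five. In this paper we adjoin two cubes at once, saving $N^{4/21}$ for each, by allowing the values of the subform to be multiplied by the cube of a varying prime.

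Let $E_s(N)$ denote the number of natural numbers up to $N$ that are not sums of $s$ positive cubes. In \S5 we prove the following theorem.

\begin{theorem}\label{theorem1.1}
For $s=4$, $5$ and $6$ one has $E_s(N)\ll N^{\theta_s+\eps}$, where
$$\theta_4=\frac{101+6\sqrt{17}}{147},\qquad \theta_5=\frac{73+6\sqrt{17}}{147},\qquad \theta_6=\theta_5-\frac13 .$$
In particular,
$$E_4(N)\ll N^{0.8554},\qquad E_5(N)\ll N^{0.6649},\qquad E_6(N)\ll N^{0.3316}.$$
\end{theorem}

Davenport \cite{Dav1939} proved that almost all natural numbers are sums of four cubes, and Br\"udern \cite{Bru1991} obtained the bound $E_4(N)\ll N^{37/42+\eps}$. Theorem 1.4 of \cite{KW2010} gives
$$E_4(N)\ll N^{37/42-\tau},\qquad E_5(N)\ll N^{5/7-\tau},\qquad E_6(N)\ll N^{3/7-2\tau}$$
for a small positive number $\tau$. The best published bounds known to us are those of Wooley \cite{Woo2015}, who showed that one may take $\tau=1/2726$. The three exponents are then $0.8805\ldots$, $0.7139\ldots$ and $0.4278\ldots$.

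The principal conclusion of Theorem \ref{theorem1.1} is that $\theta_5<\frac23$. The exponent $\frac23$ is what the inequalities of Bessel and Weyl would yield if the conjectured optimal bound for the sixth moment of the cubic Weyl sum were available. It is also the point below which the method of \cite{KW2010} saves the full factor $N^{1/3}$ on adjoining a further cube, and our bound for $E_6(N)$ is simply a corollary obtained in this way. Theorem \ref{theorem1.1} remains far from the conjecture that $E_4(N)\ll 1$.

We next describe the estimate behind the result for five cubes. Fix a smooth non-negative function $\omega$ with compact support in $(0,\infty)$, and put
\begin{equation}\label{1.1}
f_m(\alpha)=\sum_{(x,m)=1}\omega(x/P)e(\alpha x^3),
\end{equation}
where $e(z)=e^{2\pi iz}$. Theorem \ref{theorem3.3} below applies to every real $\beta$, and contains the following minor arc estimate.

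\begin{theorem}\label{theorem1.2}
Let $M=P^{1/7}$, and suppose that there are no integers $a$ and $q$ with $1\le q\le P$ and $|q\beta-a|\le P^{-11/7}$. Then, with $p$ denoting a prime,
$$\sum_{\substack{M<p\le 2M\\ p\equiv 2\ (\mathrm{mod}\ 3)}}\ \sum_{j=1}^{p^3}\Bigl|f_p\Bigl(\frac{\beta+j}{p^3}\Bigr)\Bigr|^4\ll P^{3+\eps}.$$
\end{theorem}

Thus a sum of about $P^{4/7}$ fourth powers obeys the bound that Weyl's inequality gives for just one of them. Any function of $p^3\alpha$ is constant on the points $\alpha=(\beta+j)/p^3$. The theorem therefore applies to the equation $n=x^3+y^3+p^3a$, whatever the set from which $a$ is drawn. Its analogue for the second moment goes back to Vaughan \cite{Vau1986,Vau1989}, and underlies Br\"udern's work \cite{Bru1991} on four cubes. The additional step here is a large sieve inequality, which controls the contribution of $p$ in mean square.

The subform to which we apply this estimate is a sum of three cubes, and the sixth moment needed is treated in \S4. There we use the iteration on large values introduced by Chow and Dietmann \cite{CD2026}, and developed by Davidson \cite{Dav2026}, for large exponents. The factorised sets of integers, the removal of common factors, and the choice of a divisor according to the size of the Weyl sum all come from those papers. We combine them with Vaughan's differencing \cite{Vau1989}; non-integral moments in this setting originate with Wooley \cite{Woo1995}. Given the sixth moment, our treatment of four cubes follows the plan of \cite{Bru1991}. Preliminary estimates are collected in \S2, and in \S6 we comment on the limits of the argument.

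Statements involving $\eps$ are asserted for every $\eps>0$, and the main parameter is always supposed large. Implicit constants may depend on $\eps$, on $\omega$, and on any parameters declared to be fixed. The letters $p$ and $\varpi$ denote primes. Integrals over $\alpha$ or $\beta$ without limits, and the norms $\|\cdot\|_r$, are taken over $\mathbb R/\mathbb Z$.

\section{Preliminary estimates for exponential sums}
Write
$$S(q,a,b)=\sum_{x=1}^q e((ax^3+bx)/q),\qquad S(q,a)=S(q,a,0),$$
and let $\lambda(q)$ be the largest integer whose cube divides $q$. Suppose that $(a,q)=1$. From Theorem 4.2, Lemmata 4.3 to 4.5 and Lemma 4.1 of \cite{Vau1997}, one has
\begin{equation}\label{2.1}
S(q,a)\ll q^{2/3},\qquad |S(q,a)|^2\ll q^{1+\eps}\lambda(q),\qquad S(q,a,b)\ll q^{1/2+\eps}(q,b).
\end{equation}
Theorem 4.1 of \cite{Vau1997} gives
\begin{equation}\label{2.2}
\sum_{1\le x\le X}e\bigl((a/q+\xi)x^3\bigr)=\frac{S(q,a)}{q}\int_0^Xe(\xi y^3)\,dy+O\bigl(q^{1/2+\eps}(1+X^3|\xi|)^{1/2}\bigr).
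\end{equation}
By a \emph{sum of length $X$} we mean a sum $h(\alpha)=\sum_x w_xe(\alpha x^3)$ with $0\le w_x\ll 1$, supported on $1\le x\ll X$. For such a sum, Hua's lemma \cite[Lemma 2.5]{Vau1997} and Schwarz's inequality show that
\begin{equation}\label{2.3}
\|h\|_4^4\ll X^{2+\eps},\qquad \|h\|_6^6\ll X^{7/2+\eps}.
\end{equation}
The three lemmata of this section are of a standard kind, but we include proofs.

\begin{lemma}\label{lemma2.1}
When $(a,q)=1$, one has $|S(q,a,b)|^2\ll q^{1+\eps}(q,b)$. If $q=\varpi^t$ with $\varpi\ne 3$ and $t\ge 2$, then the terms of $S(q,a,b)$ with $\varpi\nmid x$ sum to $0$ when $\varpi\mid b$, and to $S(q,a,b)$ otherwise.
\end{lemma}

\begin{proof}
The substitutions $x\mapsto x+\varpi^{t-1}z$ show that a class $x$ modulo $\varpi$ contributes nothing unless $\varpi\mid 3ax^2+b$. This proves the second assertion. When $\varpi=3$, $t\ge 3$ and $9\mid b$, the substitutions $x\mapsto x+3^{t-2}z$ show likewise that the terms with $3\nmid x$ cancel.

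By multiplicativity it suffices to prove the first assertion for $q=\varpi^t$. It follows from (\ref{2.1}) if $\varpi\nmid b$, or if $\varpi=3$ and $9\nmid b$. Otherwise it is trivial for $t=1$ and for $q=9$, and in the remaining cases only multiples of $\varpi$ contribute. Then $|S(q,a,b)|\le \varpi^{t-1}$, which suffices for $t\le 3$. For $t\ge 4$ the sum vanishes unless $\varpi^2\mid b$, in which case it equals $\varpi^2S(\varpi^{t-3},a,b/\varpi^2)$. Induction on $t$ completes the proof.
\end{proof}

\begin{lemma}\label{lemma2.2}
Given $\gamma\in\mathbb R$ and $X\ge 1$, there are coprime integers $b$ and $r\ge 1$ such that, uniformly for $U\ll X$,
$$\sum_{1\le x\le U}e(\gamma x^3)\ll X\bigl(r+X^3|r\gamma-b|\bigr)^{-1/3}+X^{3/4+\eps}.$$
\end{lemma}

\begin{proof}
Choose $r\le X^2$ with $|r\gamma-b|\le X^{-2}$. If $r>X$, use Weyl's inequality \cite[Lemma 2.4]{Vau1997}. If $r\le X$, use (\ref{2.2}) and the first bound of (\ref{2.1}), noting that the integral is $O(\min\{X,|\xi|^{-1/3}\})$.
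\end{proof}

We now define major arcs depending on a large parameter $Q$. When $\beta=a/q+z$ with $(a,q)=1$, write $\Theta=1+Q^3|z|$. Let $\grM\subset \mathbb R/\mathbb Z$ be the set of $\beta$ having such a representation with
\begin{equation}\label{2.4}
(\lambda(q)/q)^{1/2}\Theta^{-1}\ge Q^{-1/3}.
\end{equation}
Since $\lambda(q)\le q^{1/3}$, this condition implies that $q\Theta^3\le Q$, and so the representation is unique. Let $\kappa(\beta)$ be the left hand side of (\ref{2.4}) when $\beta\in\grM$, and put $\kappa(\beta)=0$ otherwise. On $\grM$ one has $\kappa^3\le q^{-1}\Theta^{-3}$.

\begin{lemma}\label{lemma2.3}
When $h$ is a sum of length $Q$, one has
$$\int\kappa^4\,d\beta\ll Q^{\eps-3}\qquad\text{and}\qquad \int\kappa^2|h|^2\,d\beta\ll Q^{\eps-1}.$$
\end{lemma}

\begin{proof}
Writing $q=\lambda(q)^3r$, we see that $\sum_{q\le Q}\lambda(q)^2/q\ll Q^\eps$, and the first bound follows. By (\ref{2.1}), the number of solutions of $x^3\equiv y^3$ modulo $q$ is
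$$q^{-1}\sum_{a=1}^q|S(q,a)|^2\ll q^{1+\eps}\sum_{r\mid q}\lambda(r)\ll q^{1+2\eps}\lambda(q).$$
For $q\le Q$, therefore, orthogonality gives $\sum_{a=1}^q|h(a/q+z)|^2\ll Q^{2+\eps}\lambda(q)$. The second bound follows on multiplying by $\lambda(q)q^{-1}\Theta^{-2}$, integrating over $z$ and summing over $q$.
\end{proof}

\section{The fourth moment on fibres}
In this section we prove Theorem \ref{theorem1.2}, in a form that includes the major arcs and composite moduli. Put
\begin{equation}\label{3.1}
M=P^{1/7},\qquad H=M^4,\qquad Q=M^6.
\end{equation}
Call $m$ \emph{admissible} if it is odd and squarefree, with all its prime factors congruent to $2$ modulo $3$. Cubing then permutes the reduced residues modulo $m^3$. Let $\calD$ be a set of admissible integers $m\asymp M$.

We first define an approximation to the sum (\ref{1.1}). Write
$$v(\xi)=\int_{-\infty}^\infty \omega(y/P)e(\xi y^3)\,dy,$$
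so that $v(\xi)\ll P(1+P^3|\xi|)^{-2}$. Suppose that $m^3\alpha=a/q+z\in\grM$, with $(m,q)=1$. If $m^3a'\equiv a\pmod q$, then $\alpha\equiv a'/q+j/m^3+z/m^3\pmod 1$ for a unique $j$ modulo $m^3$. With $c_{m^3}$ denoting Ramanujan's sum, we put
\begin{equation}\label{3.2}
f_m^*(\alpha)=\frac{S(q,a)}{q}\cdot\frac{c_{m^3}(j)}{m^3}\cdot v(z/m^3).
\end{equation}
For all other $\alpha$ we put $f_m^*(\alpha)=0$. Note that $S(q,a')=S(q,a)$. Since $\sum_j|c_{m^3}(j)|^2\le m^6$, we have
\begin{equation}\label{3.3}
\sum_{m^3\alpha=\beta}|f_m^*(\alpha)|^2\ll P^{2+\eps}\kappa(\beta)^2,
\end{equation}
the sum being over the $m^3$ solutions $\alpha\in\mathbb R/\mathbb Z$. The quantity to be estimated is
$$\Xi_m(\beta)=\sum_{m^3\alpha=\beta}|f_m(\alpha)-f_m^*(\alpha)|^2.$$

Let $\grP$ be the set of $\beta$ for which there are coprime integers $a$ and $q$ with $1\le q\le P$ and $|q\beta-a|\le PQ^{-3}$. The fraction $a/q$ is again unique, and $\grM\subset\grP$. On $\grP$ we use Poisson summation, in the spirit of the Kloosterman refinement in \cite{Bru1991}.

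\begin{lemma}\label{lemma3.1}
When $\beta\in\grP$ and $m\in\calD$, one has $\Xi_m(\beta)\ll P^{1+\eps}M^3$.
\end{lemma}

\begin{proof}
Write $\beta=a/q+z$, so that $q\Theta\le 2P$, and put $\alpha_j=(\beta+j)/m^3$. Poisson summation gives
\begin{equation}\label{3.4}
f_m(\alpha_j)=\frac1{qm^3}\sum_{b\in\mathbb Z}I(b)\sum_{\substack{r\bmod m^3\\ (r,m)=1}}e(jr^3/m^3)U_r(b),
\end{equation}
where
$$I(b)=\int_{-\infty}^\infty\omega\Bigl(\frac yP\Bigr)e\Bigl(\frac{zy^3}{m^3}-\frac{by}{qm^3}\Bigr)dy,\qquad U_r(b)=\sum_{\substack{x\bmod qm^3\\ x\equiv r\ (\mathrm{mod}\ m^3)}}e\Bigl(\frac{ax^3+bx}{qm^3}\Bigr).$$

Consider the term $b=0$. If $\varpi\mid(m,q)$, then $\varpi\nmid a+jq$, and this term vanishes by Lemma \ref{lemma2.1}. If $(m,q)=1$, the Chinese Remainder Theorem shows that it has the shape (\ref{3.2}). It therefore equals $f_m^*(\alpha_j)$ when $\beta\in\grM$. When $\beta\notin\grM$, the inequality (\ref{2.4}) fails, and the sum over $j$ of its squared modulus is $O(P^{2+\eps}Q^{-2/3})=O(P^{1+\eps}M^3)$. It remains to treat the terms with $b\ne 0$.

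Fix $\eta>0$ and put $B=P^{\eta-1}q\Theta m^3$, so that $B\le 2P^\eta m^3$. The derivative of $zy^3/m^3$ is $O(\Theta/P)$ on the range of integration. Repeated integration by parts thus shows that the terms with $|b|>B$ contribute $O(1)$ to (\ref{3.4}). For every $b$, the second derivative test gives $I(b)\ll P\Theta^{-1/2}$. We apply Parseval's identity in $j$, and then relax the condition $(r,m)=1$ to $(r,m_1)=1$, where $m_1=(m,q)$. This leaves us to estimate
$$\Sigma=\frac1{q^2m^3}\sum_{\substack{r\bmod m^3\\ (r,m_1)=1}}\Bigl|\sum_{0<|b|\le B}I(b)U_r(b)\Bigr|^2.$$

On expanding the square we meet the sums
$$V(b_1,b_2)=\sum_{\substack{x_1,x_2\bmod qm^3\\ x_1\equiv x_2\ (\mathrm{mod}\ m^3),\ (x_1,m_1)=1}}e\Bigl(\frac{a(x_1^3-x_2^3)+b_1x_1-b_2x_2}{qm^3}\Bigr).$$
Adding $q$ to both variables preserves the conditions of summation, and multiplies each term by $e((b_1-b_2)/m^3)$. Hence $V(b_1,b_2)=0$ unless $b_1\equiv b_2\pmod{m^3}$. Each class modulo $m^3$ contains $O(P^\eta)$ of our integers $b$, so that
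\begin{equation}\label{3.5}
\Sigma\ll \frac{P^{2+\eta}}{q^2m^3\Theta}\sum_{0<|b|\le B}V(b,b).
\end{equation}

The sum $V(b,b)$ is a product of local factors, in each of which $a$ and $b$ are multiplied by a unit that we suppress. Let $\varpi^t\,\|\,q$. If $\varpi\nmid m$, the factor at $\varpi$ is $|S(\varpi^t,a,b)|^2$. If $\varpi\mid m$ and $t=0$, it is $\varpi^3$. If $\varpi\mid m_1$, it is
$$\varpi^{-3}\sum_{j\bmod\varpi^3}\Bigl|\sum_{\substack{x\bmod\varpi^{t+3}\\ \varpi\nmid x}}e\Bigl(\frac{(a+j\varpi^t)x^3+bx}{\varpi^{t+3}}\Bigr)\Bigr|^2,$$
which is $O(\varpi^{(t+3)(1+\eps)})$ by Lemma \ref{lemma2.1}. By the same lemma, then, one has $V(b,b)\ll P^\eps qm^3(q,b)$. Since $\sum_{0<|b|\le B}(q,b)\ll q^\eps B$, we find from (\ref{3.5}) that $\Sigma\ll P^{1+2\eta+\eps}m^3$. As $\eta$ is arbitrary, the lemma follows.
\end{proof}

Outside $\grP$ we average over $m$. The next lemma shows that the sequences $e(\beta m^6h^3/4)$, indexed by $h$, are almost orthogonal. Fix a large constant $C_1$, and write
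$$\Gamma(m_1,m_2)=\max_{U\le C_1H}\Bigl|\sum_{1\le h\le U}e\bigl(\tfrac14\beta(m_1^6-m_2^6)h^3\bigr)\Bigr|.$$

\begin{lemma}\label{lemma3.2}
When $\beta\notin\grP$ and $m_1\in\calD$, one has $\sum_{m_2\in\calD}\Gamma(m_1,m_2)\ll P^\eps H$.
\end{lemma}

\begin{proof}
Choose coprime $a$ and $q$ with $q\le M^9$ and $|q\beta-a|\le M^{-9}$. Fix $\eta>0$ and a divisor $n_0$ of $m_1$, and put $W=M/n_0$. There are $O(W)$ integers $m_2\ne m_1$ in $\calD$ with $(m_1,m_2)=n_0$. It suffices to show that only $O(P^\eps)$ of them satisfy
\begin{equation}\label{3.6}
\Gamma(m_1,m_2)>H^{1+\eta}/W.
\end{equation}

Suppose that (\ref{3.6}) holds. Write $m_i=n_0n_i$, $k=m_1^6-m_2^6$ and $d=(q,n_1^6-n_2^6)$. Then $n_0^6W^5\ll |k|\ll M^6$ and $(q,k)\le n_0^6d$. Since $W\le H^{1/4}$, Lemma \ref{lemma2.2} supplies integers $b$ and $r\ge 1$ with
$$r+H^3|rk\beta-4b|\ll W^3H^{-3\eta}.$$
Consequently
$$|rka-4bq|\le r|k|\,|q\beta-a|+q|rk\beta-4b|\ll H^{-3\eta},$$
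and so $rka=4bq$. Thus $q\mid rk$, whence $q\le rn_0^6d$. It follows that
$$q\ll dM^6W^{-3}\qquad\text{and}\qquad Q^3|q\beta-a|=\frac{Q^3q|rk\beta-4b|}{r|k|}\ll dM^6W^{-2}.$$
If $d\le W$, both quantities are $O(M^6)$, contrary to the hypothesis $\beta\notin\grP$. Hence $d>W$.

There are $O(P^\eps)$ possible divisors $d$ of $q$. Since $(n_1,n_2)=1$, we have $(n_1,d)=1$, and so the congruence $n_2^6\equiv n_1^6\pmod d$ confines $n_2$ to $O(d^\eps)$ residue classes. Each class contains $O(1)$ positive integers $n_2\ll W$, and this completes the proof.
\end{proof}

\begin{theorem}\label{theorem3.3}
Uniformly in $\beta$, one has
$$\sum_{m\in\calD}\Xi_m(\beta)^t\ll P^\eps M(PM^3)^t\qquad (t=1,2).$$
\end{theorem}

\begin{proof}
By Cauchy's inequality we may suppose that $t=2$. By Lemma \ref{lemma3.1} we may suppose that $\beta\notin\grP$, so that $f_m^*$ vanishes on the fibre. We apply Parseval's identity, and then include the classes $r$ that are not coprime to $m$. This gives
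$$\Xi_m(\beta)\le m^3\sum_{r\bmod m^3}\Bigl|\sum_{x\equiv r\ (\mathrm{mod}\ m^3)}\omega(x/P)e(\beta x^3/m^3)\Bigr|^2.$$
Expand the square, and write $x_1-x_2=hm^3$ and $x_1+x_2=u$. Then
\begin{equation}\label{3.7}
\Xi_m(\beta)\ll M^3(P+|\Psi_m|),
\end{equation}
where, with $\Omega(y_1,y_2)=\omega(\frac12(y_1+y_2))\omega(\frac12(y_1-y_2))$,
$$\Psi_m=\sum_{1\le h\le C_1H}\ \sum_{\substack{1\le u\le C_1P\\ u\equiv h\ (\mathrm{mod}\ 2)}}\Omega\Bigl(\frac uP,\frac{hm^3}P\Bigr)e\bigl(\tfrac14\beta(3hu^2+h^3m^6)\bigr).$$
Fourier inversion separates the variables. One has
$$\Psi_m=\iint_{\mathbb R^2}\widehat\Omega(\xi,\zeta)\sum_hb_h(\xi)e\bigl(\tfrac14\beta m^6h^3+\zeta hm^3/P\bigr)\,d\xi\,d\zeta,$$
in which $\widehat\Omega$ decays rapidly, and $b_h(\xi)=\sum_ue(\frac34\beta hu^2+\xi u/P)$ does not depend on $m$.

Choose coprime $a$ and $q$ with $q\le PH$ and $|q\beta-a|\le (PH)^{-1}=PQ^{-3}$. As $\beta\notin\grP$, we have $q>P$. Weyl differencing and the divisor bound give
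\begin{align*}
\sum_h|b_h(\xi)|^2&\ll PH+P^\eps\sum_{1\le n\ll PH}\min\{P,\|n\beta\|^{-1}\}\\
&\ll PH+P^\eps(PH/q+1)(P+q\log q)\ll P^{1+2\eps}H.
\end{align*}

By partial summation, the Gram matrix of the vectors $(e(\frac14\beta m^6h^3+\zeta hm^3/P))_h$ has entries $O((1+|\zeta|)\Gamma(m_1,m_2))$. The norm of a Hermitian matrix is at most its largest absolute row sum, as in Bombieri's form of the large sieve. Lemma \ref{lemma3.2} therefore yields
$$\sum_{m\in\calD}\Bigl|\sum_hb_h(\xi)e\bigl(\tfrac14\beta m^6h^3+\zeta hm^3/P\bigr)\Bigr|^2\ll(1+|\zeta|)P^{1+\eps}H^2.$$
By Minkowski's inequality, $\sum_m|\Psi_m|^2\ll P^{1+\eps}H^2=P^{2+\eps}M$. The theorem now follows from (\ref{3.7}).
\end{proof}

Since $M(PM^3)^2=P^3$, and a sum of fourth powers is at most the square of the sum of squares, Theorem \ref{theorem1.2} follows from the case $t=2$, $\beta\notin\grP$.

\section{An auxiliary sixth moment}
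We now construct the generating function for the other three cubes. Fix a natural number $J$, retain the notation (\ref{3.1}), and put $T=M^{1/J}$. For $1\le i\le 3J$, let $\mathcal P_i$ be the set of primes $\varpi\equiv 2\pmod 3$ in $(2^{i-1}T,2^iT]$. For $I\subseteq\{1,\dots,3J\}$, let $\calD_I$ be the set of products $\prod_{i\in I}\varpi_i$ with $\varpi_i\in\mathcal P_i$. When $0<Y\le M^4$, define
$$g_{I,Y}(\alpha)=\sum_{l\in\calD_I}\ \sum_{Y<y\le 2Y}e(\alpha l^3y^3),\qquad L=T^{|I|},\qquad X=LY.$$
An integer $x\ll P$ has $O(1)$ prime factors exceeding $T$. Thus $g_{I,Y}$ is a sum of length $X$, supported on $X\le x\ll X$. It vanishes when $Y<\frac12$. We write $g(\alpha;P)$ for the sum with $I=\{1,\dots,3J\}$ and $Y=M^4$, which has length $P$.

The first lemma is Vaughan's differencing argument. When $h$ is a sum of length $X$, we write $h_m$ for the part of $h$ with $(x,m)=1$.

\begin{lemma}\label{lemma4.1}
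Let $h$ be a sum of length $X$, with coefficients $w_x$, and let $\calD$ be a set of admissible integers $m\asymp D$. Put
$$F(\beta)=\sum_{m\in\calD}\ \sum_{\substack{x_1\equiv x_2\ (\mathrm{mod}\ m^3)\\ x_1\ne x_2,\ (x_1,m)=1}}w_{x_1}w_{x_2}e\bigl(\beta(x_1^3-x_2^3)/m^3\bigr).$$
Then $\|F\|_2\ll X^{1+\eps}/D$, and there is a number $F_0\ll DX$, independent of $\beta$, with
$$\sum_{m\in\calD}m^{-3}\sum_{m^3\alpha=\beta}|h_m(\alpha)|^2=F_0+F(\beta).$$
\end{lemma}

\begin{proof}
The identity follows from orthogonality, the number $F_0$ arising from the terms $x_1=x_2$. The sum $F$ has $O(X^2/D^2)$ terms. If a term has frequency $n$, then with $x_1-x_2=km^3$ one has
$$4n=k\bigl(3(x_1+x_2)^2+(km^3)^2\bigr).$$
Given $n\ne 0$, there are $O(X^\eps)$ choices for $k$, and then $O(X^\eps)$ representations of $4n/k$ by the form $3u^2+v^2$. Each frequency thus occurs $O(X^\eps)$ times, and Parseval's identity gives the bound for $\|F\|_2$.
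\end{proof}

The next two lemmata use the same decomposition of $g=g_{I,Y}$. Let $I_0$ be a non-empty subset of $I$, and put $\calD=\calD_{I_0}$, $D=T^{|I_0|}$ and $g'=g_{I\setminus I_0,Y}$. Then $g'$ has length $X/D$, and $g(\alpha)=\sum_{m\in\calD}g'(m^3\alpha)$. Given $V>0$, put
$$\grL=\{\beta:|g'(\beta)|\ge V/D\},\qquad G=|g'|1_{\grL}.$$
Since $\calD$ has at most $D/2$ elements, we have
\begin{equation}\label{4.1}
|g(\alpha)|\le 2\sum_{m\in\calD}G(m^3\alpha)\qquad\text{whenever $|g(\alpha)|\ge V$}.
\end{equation}
Let $\grB$ be the set of $\alpha$ for which $|g_m(\alpha)|<\frac12|g(\alpha)|$ for some $m\in\calD$. M\"obius inversion in both $l$ and $y$ gives
$$g_m(\alpha)=\sum_{d_1\mid m}\sum_{d_2\mid m}\mu(d_1)\mu(d_2)g_{I\setminus I_1,Y/d_2}(d_1^3d_2^3\alpha),$$
where $I_i\subseteq I_0$ is defined by $d_i\in\calD_{I_i}$. There are $O(1)$ terms here, and so
\begin{equation}\label{4.2}
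|g(\alpha)|\ll\max_{d_1d_2>1}|g_{I\setminus I_1,Y/d_2}(d_1^3d_2^3\alpha)|\qquad(\alpha\in\grB),
\end{equation}
the maximum being over all $I_i\subseteq I_0$ and $d_i\in\calD_{I_i}$. Put $D_i=T^{|I_i|}$. For given $I_1$ and $I_2$ there are $O(D_1D_2)$ sums in (\ref{4.2}). Each has length of order $X/(D_1D_2)$, and at most $X/T$.

Fix a number $\nu$ with $2<\nu<\frac12(1+\sqrt{17})$. Then $\nu^2-\nu-4<0$, so that we may define a positive number $C$, independent of $J$, by
$$\frac1C=\frac1\nu-\frac{\nu-2}{4-\nu}.$$
Also, write $\Phi(A,L)=A^{-2}\min\{A,L\}^{2-\nu}$.

\begin{lemma}\label{lemma4.2}
Uniformly in $I$, $Y$ and $A>0$, one has
$$\meas\{\alpha:|g_{I,Y}(\alpha)|^2\ge AX\}\ll T^{C+\eps}\Phi(A,L).$$
\end{lemma}

\begin{proof}
Let $\mathfrak A$ be the set in question, and put $B=\min\{A,L\}$ and $\Phi=\Phi(A,L)$. We may suppose that $Y\ge\frac12$. If $B\le T^C$, the conclusion follows from the fourth moment in (\ref{2.3}). This covers the case $X\le 1$. We proceed by induction on the least integer $n\ge0$ with $X\le T^n$. As $n\le 7J$, the constants and the factors $T^\eps$ lost at each step are harmless.

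Suppose that $B>T^C$. By the definition of $C$, there is a power $D$ of $T$ with
\begin{equation}\label{4.3}
B^{(\nu-2)/(4-\nu)}\le D\le B^{1/\nu}.
\end{equation}
Then $1<D\le L$, and we use the above decomposition with this value of $D$ and with $V^2=AX$. By (\ref{4.2}) and the inductive hypothesis,
$$\meas(\mathfrak A\cap\grB)\ll T^{C+\eps}\sum_{I_1,I_2}D_1D_2\,\Phi(AD_1D_2,L/D_1)\ll T^{C+\eps}\Phi,$$
since $\Phi(AD_1D_2,L/D_1)\le(D_1D_2)^{-2}D_1^{\nu-2}\Phi$ and $\nu<3$.

When $\alpha\in\mathfrak A\setminus\grB$, it follows from (\ref{4.1}) that $V^3\le 8\sum_m|g_m(\alpha)|^2G(m^3\alpha)$. On integrating and applying Lemma \ref{lemma4.1}, we obtain
$$V^3\meas(\mathfrak A\setminus\grB)\ll\int(F_0+F)G\,d\beta\ll DX\|G\|_1+X^{1+\eps}D^{-1}\|G\|_2.$$
Now $\Phi(A/D,L/D)=D^\nu\Phi$. For $u\ge 1$, the inductive hypothesis therefore shows that $|g'|\ge uV/D$ on a set of measure $O(T^{C+\eps}u^{-4}D^\nu\Phi)$. Hence $\|G\|_r^r\ll T^{C+\eps}(V/D)^rD^\nu\Phi$ for $r=1,2$, and so
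$$\meas(\mathfrak A\setminus\grB)\ll T^{C+\eps}A^{-1}\bigl(D^\nu\Phi+(D^{\nu-4}\Phi)^{1/2}\bigr).$$
By (\ref{4.3}) one has $D^\nu\le A$ and $D^{\nu-4}\le B^{2-\nu}=A^2\Phi$. The right hand side is thus $O(T^{C+\eps}\Phi)$, as required.
\end{proof}

\begin{lemma}\label{lemma4.3}
Let $\delta>\frac17(\sqrt{17}-3)$. If $J$ is sufficiently large in terms of $\delta$, then
\begin{equation}\label{4.4}
\int|g(\alpha;P)|^6\,d\alpha\ll P^{3+\delta}.
\end{equation}
\end{lemma}

\begin{proof}
Put $\Lambda=T^CM^{\nu(3-\nu)}$. By the same induction as before, we show that
\begin{equation}\label{4.5}
\|g_{I,Y}\|_6^6\ll \Lambda XP^{2+\eps}
\end{equation}
for all $I$ and $Y$. As $\nu$ approaches $\frac12(1+\sqrt{17})$, the exponent $\nu(3-\nu)$ decreases to $\sqrt{17}-3$. The lemma will therefore follow on choosing first $\nu$ and then $J$.

If $X\le P/M$, then (\ref{4.5}) follows from (\ref{2.3}), because $X^{5/2}\le P^2M$ and $\Lambda\ge M$. Otherwise $L\ge M^3X/P>M^2$. We may then use the decomposition with $D=M$ and $V^2=M^\nu X$. By (\ref{4.2}) and the inductive hypothesis, the contribution of $\grB$ to (\ref{4.5}) is acceptable.

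Note that $\min\{M^\nu,L\}\ge M^\nu X/P$, and that $(X/P)^{2-\nu}\le P/X$. Lemma \ref{lemma4.2} and a dyadic dissection therefore give
$$\int_{|g|<V}|g|^6\,d\alpha\ll T^{C+\eps}X^3M^{3\nu}\Phi(M^\nu,L)\ll\Lambda X^2P^{1+\eps},$$
which is also acceptable. The set $\grL$ is defined by $|g'|^2\ge M^{\nu-1}(X/M)$, and so in the same way
\begin{align}
\int_{\grL}|g'|^4\,d\beta&\ll T^{C+\eps}(X/M)^2(P/X)M^{(\nu-1)(2-\nu)}\ll\Lambda XP^{1+\eps}M^{-4},\label{4.6}\\
\int_{\grL^c}|g'|^8\,d\beta&\ll T^{C+\eps}(X/M)^4(P/X)M^{(\nu-1)(4-\nu)}\ll(\Lambda XP^{1+\eps}M^{-2})^2.\label{4.7}
\end{align}
In the last step we used the inequality $(\nu-1)(4-\nu)<2\nu(3-\nu)$, which is equivalent to $\nu^2-\nu-4<0$.

For the remaining $\alpha$, it follows from (\ref{4.1}) and H\"older's inequality that
$$|g(\alpha)|^6\ll M^3\sum_{m\in\calD}|g_m(\alpha)|^2G(m^3\alpha)^4.$$
In the notation of Lemma \ref{lemma4.1}, it therefore suffices to prove that
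\begin{equation}\label{4.8}
\int_{\grL}(F_0+F)|g'|^4\,d\beta\ll\Lambda XP^{2+\eps}M^{-3}.
\end{equation}
The term $F_0$ is dealt with by (\ref{4.6}). By Schwarz's inequality, Lemma \ref{lemma4.1} and (\ref{4.7}), the integral of $|F||g'|^4$ over $\grL^c$ also obeys the bound (\ref{4.8}). We are left with the integral of $F|g'|^4$ over the whole circle.

Let $k$ be the power of $2$ with $P\le kX<2P$. Choose $\omega$, depending only on $J$, so that $\omega(kx/P)\ge 1$ for every $x$ occurring in $g$. Let $F^\sharp$ be the function of Lemma \ref{lemma4.1} formed with the coefficients $\omega(x/P)$. As $m$ is odd, each term $(m,x_1,x_2)$ of $F$ gives a term $(m,kx_1,kx_2)$ of $F^\sharp$. All the Fourier coefficients involved are non-negative, and hence
$$0\le\int F(\beta)|g'(\beta)|^4\,d\beta\ll\int F^\sharp(\beta)|g'(k^3\beta)|^4\,d\beta.$$
Since $\|F^\sharp\|_2\ll P^{1+\eps}/M$, the set where $k^3\beta\notin\grL$ is again dealt with by (\ref{4.7}). Theorem \ref{theorem3.3} with $t=1$, together with (\ref{3.3}), shows that
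$$F^\sharp(\beta)\ll P^{1+\eps}M\bigl(1+H\kappa(\beta)^2\bigr).$$
Moreover, $g'(k^3\beta)$ is a sum of length $Q$, and is $O(X/M)$. By (\ref{4.6}) and Lemma \ref{lemma2.3}, the set where $k^3\beta\in\grL$ therefore contributes
$$\ll P^{1+\eps}M\bigl(\Lambda XPM^{-4}+H(X/M)^2Q^{-1}\bigr)\ll\Lambda XP^{2+\eps}M^{-3}.$$
This proves (\ref{4.8}), and with it the lemma.
\end{proof}

In the application we use the sum $g(\beta;Q)$, defined with $Q$ in place of $P$. Its unrestricted variable $y$ makes it easy to estimate on $\grM$.

\begin{lemma}\label{lemma4.4}
When $\beta\in\grM$, one has $g(\beta;Q)\ll Q^{1+\eps}(\kappa(\beta)+Q^{-1/7})$.
\end{lemma}

\begin{proof}
Here $Y=Q^{4/7}$ and $l\asymp Q^{3/7}$. Write $\beta=a/q+z$ and $\gamma=l^3\beta$, and let $b_0/r_0$ be the fraction $l^3a/q$ in lowest terms. Then $r_0+Y^3|r_0\gamma-b_0|\asymp r_0\Theta\le Y^{7/4}$. Let $b/r$ be given by Lemma \ref{lemma2.2} with $X=Y$. The sum over $y$ is $O(Y^{3/4+\eps})$ unless $r+Y^3|r\gamma-b|\le Y^{3/4}$. In the latter case $|b_0r-br_0|\ll Y^{-1/2}$, so the two fractions agree and $r_0\Theta\ll Y^{3/4}$. In either case, by (\ref{2.1}) and (\ref{2.2}),
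$$\sum_{Y<y\le 2Y}e(\gamma y^3)\ll Y^{1+\eps}(\lambda(r_0)/r_0)^{1/2}\Theta^{-1}+Y^{3/4+\eps}.$$
As $l$ is squarefree, one has $\lambda(r_0)/r_0\le(q,l)^2\lambda(q)/q$. The lemma follows on summing over $l$, since $\sum_l(q,l)\ll Q^{3/7+\eps}$.
\end{proof}

\section{Sums of four, five and six cubes}
We treat four and five cubes together. As in \cite{Woo2002,KW2010}, we work with an exponential sum over the exceptional set.

\begin{proof}[The proof of Theorem \ref{theorem1.1}]
Fix $\delta>\frac17(\sqrt{17}-3)$, and fix $J$ as in Lemma \ref{lemma4.3}. Write $g(\beta)=g(\beta;Q)$. There is a constant $C_0\ge 1$, depending only on $J$, such that $ly\le C_0Q$ throughout the ranges of $l$ and $y$ in this sum. Given a large number $N$, define $P$ by $N=48C_0^3P^3$, and adopt the notation (\ref{3.1}). Choose $\omega$ with $\omega\ge 1$ on $[1,5C_0]$, and let $\calD$ be the set of primes $p\equiv 2\pmod 3$ in $(M,2M]$.

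Let $t\in\{1,2\}$, and let $\calZ$ be the set of integers in $(N,2N]$ that are not sums of $t+3$ positive cubes. Put
$$Z=\operatorname{card}(\calZ),\qquad K(\alpha)=\sum_{n\in\calZ}e(-n\alpha),\qquad Z_t=P^3Q^\delta H^{-t},\qquad \Pi=P^tM^{-3}.$$
We shall prove that $Z\ll P^\eps Z_t$, and so we may suppose that $Z\ge Q$. For each $p\in\calD$, orthogonality gives
\begin{equation}\label{5.1}
0=\int f_p(\alpha)^tg(p^3\alpha)^3K(\alpha)\,d\alpha=I_1(p)+I_2(p)+I_3(p).
\end{equation}
Here $I_1$ and $I_2$ are obtained by replacing $f_p^t$ with $(f_p^*)^t$ and $(f_p-f_p^*)^t$, respectively. When $t=2$ the integral $I_3$ corresponds to $2f_p^*(f_p-f_p^*)$, and when $t=1$ it is absent.

We begin with $I_2$. Theorem \ref{theorem3.3} and Lemma \ref{lemma4.3} show that
$$\sum_p\int|f_p-f_p^*|^{2t}|g(p^3\alpha)|^6\,d\alpha\le M^{-3}\int\sum_p\Xi_p(\beta)^t|g(\beta)|^6\,d\beta\ll P^\eps M\Pi^2Z_t.$$
Since $\|K\|_2^2=Z$, the Cauchy-Schwarz inequality gives
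\begin{equation}\label{5.2}
\sum_p|I_2(p)|\ll P^\eps M\Pi(ZZ_t)^{1/2}.
\end{equation}

Let $\grM_1$ be the subset of $\grM$ on which $\kappa\ge Q^{-1/7}$, and put $\grM_2=\grM\setminus\grM_1$. By Lemma \ref{lemma4.4}, we have $g\ll Q^{1+\eps}\kappa$ on $\grM_1$, and $g\ll Q^{6/7+\eps}$ on $\grM_2$. To estimate $I_3$ we use the bound $|K|\le Z$, and apply Cauchy's inequality on each fibre with (\ref{3.3}) and Lemma \ref{lemma3.1}. Recalling that $\kappa\ge Q^{-1/3}$ on $\grM$, we deduce from Lemma \ref{lemma2.3} that
\begin{align}
I_3(p)&\ll P^\eps\Pi Z\int_{\grM}Q^{-1/3}\kappa|g|^3\,d\beta\notag\\
&\ll P^{2\eps}\Pi Z\Bigl(Q^{8/3}\int\kappa^4\,d\beta+Q^{6/7}\int\kappa^2|g|^2\,d\beta\Bigr)\ll P^{3\eps}\Pi ZQ^{-1/7}.\label{5.3}
\end{align}

We turn to $I_1$. Define
$$\sigma_p(n)=\sum_{j\bmod p^3}\bigl(p^{-3}c_{p^3}(j)\bigr)^te(-jn/p^3),\qquad K_p(\alpha)=\sum_{n\in\calZ}\sigma_p(n)e(-n\alpha).$$
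Then $p^{3t-3}\sigma_p(n)$ counts the representations of $n$ as a sum of $t$ reduced residues modulo $p^3$. Thus $0\le\sigma_p(n)\le 1$, and $\sigma_p(n)\ge\frac12$ when $p\nmid n$. For $\beta=a/q+z\in\grM$, put $\widetilde K(\beta)=K_p(a'/q+z/p^3)$ if $p\nmid q$, and $\widetilde K(\beta)=0$ otherwise. Summing over each fibre, we find from (\ref{3.2}) that
\begin{equation}\label{5.4}
I_1(p)=p^{-3}\int_{\grM}\bigl(q^{-1}S(q,a)v(z/p^3)\bigr)^tg(\beta)^3\widetilde K(\beta)\,d\beta.
\end{equation}
Including the factor $p^{-3}$, the integrand is $O(P^\eps\Pi\kappa^t|g|^3|\widetilde K|)$.

We need two mean values of $\widetilde K$. The map $\beta\mapsto a'/q+z/p^3$ is injective and has derivative $p^{-3}$, so Parseval's identity gives
\begin{equation}\label{5.5}
\int_{\grM}|\widetilde K|^2\,d\beta\le p^3Z.
\end{equation}
Also, arguing as in Lemma 2 of \cite{Bru1988}, we use the bound $\kappa^3\le q^{-1}\Theta^{-3}$ and sum over all $a'$ modulo $q$. This yields
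\begin{equation}\label{5.6}
\int_{\grM}\kappa^3|\widetilde K|^2\,d\beta\ll Q^{-3}\sum_{q\le Q}\ \sum_{\substack{n_1,n_2\in\calZ\\ q\mid n_1-n_2}}1\ll Q^{\eps-3}(QZ+Z^2)\ll Q^{\eps-3}Z^2.
\end{equation}

Put $R=Q^{1/(14J)}$, and let $\grN\subset\grM_1$ be the set of $\beta=a/q+z$ with $q\le R$ and $|z|\le RQ^{-3}$. Outside $\grN$ one has $\kappa\le R^{-1/3}$. By Schwarz's inequality, (\ref{5.6}) and Lemma \ref{lemma2.3}, the contribution of $\grM_1\setminus\grN$ to (\ref{5.4}) is
\begin{equation}\label{5.7}
\ll P^\eps\Pi Q^3\Bigl(\int_{\grM}\kappa^3|\widetilde K|^2\,d\beta\Bigr)^{1/2}\Bigl(R^{-1/3}\int\kappa^4\,d\beta\Bigr)^{1/2}\ll P^{2\eps}\Pi ZR^{-1/6}.
\end{equation}
When $t=2$, the contribution of $\grM_2$ is $O(P^\eps\Pi ZQ^{-1/7})$, just as in (\ref{5.3}). When $t=1$, we see from (\ref{5.5}) that it is
\begin{equation}\label{5.8}
\ll P^\eps\Pi Q^{12/7}\Bigl(M^3Z\int\kappa^2|g|^2\,d\beta\Bigr)^{1/2}\ll P^{2\eps}\Pi\bigl(ZP^3Q^{-4/7}\bigr)^{1/2}.
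\end{equation}
Here $P^3Q^{-4/7}\le Z_1$, because $\delta>\frac2{21}$.

It remains to evaluate the contribution of $\grN$. Every prime factor of $pl$ exceeds $R$. On $\grN$, therefore, it follows from (\ref{2.2}) that, with $Y=Q^{4/7}$,
$$g(\beta)=q^{-1}S(q,a)u(z)+O(Q^{3/7}R^2),\qquad u(z)=\sum_l\int_Y^{2Y}e(zl^3y^3)\,dy.$$
The measure of $\grN$ is $O(R^3Q^{-3})$, and so $\grN$ contributes to (\ref{5.4}) the amount
\begin{equation}\label{5.9}
\sum_{n\in\calZ}\sigma_p(n)\grS(n;R)\grJ_p(n;R)+O(\Pi ZR^5Q^{-4/7}),
\end{equation}
where
$$\grS(n;R)=\sum_{q\le R}A(q),\qquad A(q)=\sum_{\substack{a=1\\ (a,q)=1}}^q\bigl(q^{-1}S(q,a)\bigr)^{t+3}e(-an/q),$$
and
$$\grJ_p(n;R)=\int_{|\xi|\le R(pQ)^{-3}}v(\xi)^tu(p^3\xi)^3e(-n\xi)\,d\xi.$$
Both $\grS(n;R)$ and $\grJ_p(n;R)$ are real.

The complete series $\sum_qA(q)$ is the singular series for four or five cubes, which is bounded below by a positive absolute constant (see \cite[Chapter 4]{Vau1997}). The function $A$ is multiplicative, and $A(\varpi^h)\ll\varpi^{-h/3}$ by (\ref{2.1}). When $\varpi\nmid 3n$, one has $A(\varpi^h)=0$ for $h\ge 2$ by Hensel's lemma, and $A(\varpi)\ll\varpi^{-3/2}$ on expressing $S(\varpi,a)$ in terms of Gauss sums. Hence $\sum_qq^{1/4}|A(q)|\ll n^\eps$, and consequently $\grS(n;R)\gg 1$.

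Extending the integral $\grJ_p(n;R)$ to the real line incurs an error $O(P^{t-3}u(0)^3/R)$. By Fourier inversion, the extended integral equals
$$\sum_{l_1,l_2,l_3}\int_{[Y,2Y]^3}W_t\bigl(n-p^3(l_1^3y_1^3+l_2^3y_2^3+l_3^3y_3^3)\bigr)\,d\mathbf y,$$
where $W_1(w)=\frac13w^{-2/3}\omega(w^{1/3}/P)$ and $W_2=W_1*W_1$. The argument of $W_t$ lies in $[\frac12N,2N]$, and there $W_t\gg P^{t-3}$ by our choice of $\omega$. The Prime Number Theorem modulo $3$ gives $u(0)\gg Q(\log Q)^{-3J}$. Thus $\grJ_p(n;R)\gg\Pi(\log P)^{-9J}$.

Each $n\in\calZ$ is divisible by only $O(1)$ primes of $\calD$. When summed over $p$, the main term in (\ref{5.9}) is therefore $\gg M\Pi Z(\log P)^{-9J-1}$. On collecting (\ref{5.1}) to (\ref{5.9}), we arrive at the inequality
$$Z(\log P)^{-9J-1}\ll P^\eps\bigl(ZR^{-1/6}+(ZZ_t)^{1/2}\bigr).$$
Since $R$ is a fixed positive power of $P$, we conclude that
\begin{equation}\label{5.10}
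Z\ll P^\eps Z_t\ll N^{1-4t/21+2\delta/7+\eps}.
\end{equation}
We sum over dyadic intervals and take $\delta$ sufficiently close to $\frac17(\sqrt{17}-3)$. The cases $t=1$ and $t=2$ then give the bounds claimed for $E_4(N)$ and $E_5(N)$.

Finally, apply the second estimate of \cite[Theorem 1.3(a)]{KW2010} to the set of sums of five cubes. It shows that
$$E_6(3N)-E_6(2N)\ll N^{\eps-1/3}E_5(3N)+N^{\eps-1}E_5(3N)^2.$$
As $\theta_5<\frac23$, the right hand side is $O(N^{\theta_5-1/3+\eps})$. Summing over such intervals, we obtain the bound for $E_6(N)$.
\end{proof}

\section{Further remarks on the limits of the method}
The exponent in (\ref{5.10}) displays the two ingredients separately. Each of the $t$ outer cubes saves $\frac4{21}$, and the sixth moment costs $\frac27\delta$. Had the fifth cube been adjoined by means of Weyl's inequality, we would have obtained only the exponent $\theta_4-\frac16=0.6886\ldots$ for $E_5(N)$. It is the case $t=2$ of Theorem \ref{theorem3.3} that carries the bound past $\frac23$.

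When $t=2$, the proof uses no property of $\delta$ other than (\ref{4.4}). If that estimate were known for every $\delta>0$, then we would have $E_5(N)\ll N^{13/21+\eps}$. Even an optimal sixth moment would therefore not show, by this argument, that all large integers are sums of five cubes. We have not been able to reach that conclusion.

\begin{thebibliography}{99}
\bibitem{Bru1988} J. Br\"udern, \emph{A problem in additive number theory}, Math. Proc. Cambridge Philos. Soc. \textbf{103} (1988), 27--33.
\bibitem{Bru1991} J. Br\"udern, \emph{On Waring's problem for cubes}, Math. Proc. Cambridge Philos. Soc. \textbf{109} (1991), 229--256.
\bibitem{CD2026} S. Chow and R. Dietmann, \emph{A linear bound in Waring's problem}, arXiv:2611.29821.
\bibitem{Dav1939} H. Davenport, \emph{On Waring's problem for cubes}, Acta Math. \textbf{71} (1939), 123--143.
\bibitem{Dav2026} M. Davidson, \emph{Linear bounds and restricted moments in Waring's problem}, arXiv:2611.38306.
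\bibitem{KW2010} K. Kawada and T. D. Wooley, \emph{Relations between exceptional sets for additive problems}, J. London Math. Soc. (2) \textbf{82} (2010), 437--458.
\bibitem{Vau1986} R. C. Vaughan, \emph{On Waring's problem for cubes}, J. Reine Angew. Math. \textbf{365} (1986), 122--170.
\bibitem{Vau1989} R. C. Vaughan, \emph{A new iterative method in Waring's problem}, Acta Math. \textbf{162} (1989), 1--71.
\bibitem{Vau1997} R. C. Vaughan, \emph{The Hardy-Littlewood method}, 2nd edition, Cambridge University Press, Cambridge, 1997.
\bibitem{Woo1995} T. D. Wooley, \emph{Breaking classical convexity in Waring's problem: sums of cubes and quasi-diagonal behaviour}, Invent. Math. \textbf{122} (1995), 421--451.
\bibitem{Woo2002} T. D. Wooley, \emph{Slim exceptional sets for sums of cubes}, Canad. J. Math. \textbf{54} (2002), 417--448.
\bibitem{Woo2015} T. D. Wooley, \emph{Sums of three cubes, II}, Acta Arith. \textbf{170} (2015), 73--100.
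\end{thebibliography}
\end{document}
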